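\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Ln{\mathcal{L}^n}
\newcommand\Hn{\mathcal{H}^{n-1}}
\newcommand\Id{\mathrm{Id}}
\newcommand\qq{\mathfrak{q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large When does a one-sided bound on the strain\\[2mm] control the rotation?}\\[5mm]
{Claude. Autonomous unpublished manuscript}\\[5mm]
\begin{minipage}[c]{0.85\textwidth}
{\bf Abstract.} Korn's inequality fails in $L^1$, and for this reason $BD$ is larger than $BV$. We show that higher integrability of only one sign of the strain suffices to control the rotation. We prove in every dimension a Korn inequality which bounds the rotation by the geometric mean of norms of the positive and the negative part of the strain. Consequently a $BD$ function whose strain has negative part in $L^p$, $p>1$, is in $BV$. This applies to no-tension materials and to opening cracks of infinite area. We find the exact integrability threshold, which in the scale $L\log^\alpha L$ is $\alpha>2$, and we classify the sets of crack modes which force bounded variation. The main tool is a truncation theorem proven by optimal transport: if $Eu\ge -g\,\Id$, then $u+\lambda x$ is monotone outside a set of measure at most $c\|g\|_{L^1}/\lambda$.
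\end{minipage}
\end{center}

\section{Introduction}

Let $\Omega\subseteq\R^n$ be open, $n\ge2$. The distributional gradient of a displacement $u\in L^1(\Omega;\R^n)$ is the sum of the strain $Eu:=(Du+Du^T)/2$ and the rotation $Wu:=(Du-Du^T)/2$. One says that $u$ has bounded deformation, $u\in BD(\Omega)$, if the strain is a bounded measure. In this case
\begin{equation*}
Eu=e(u)\Ln+E^su,
\end{equation*}
where $E^su$ is singular with respect to the Lebesgue measure, and $u\in SBD(\Omega)$ if $E^su$ is concentrated on the jump set $J_u$. We refer to \cite{Temam,ACD} for these spaces and to \cite{AFP} for $BV$ and $SBV$.

By Ornstein's theorem \cite{Ornstein}, see also \cite{CFM}, the rotation of a $BD$ function need not be a measure. In fact $BV$ is not even norm dense in $BD$ \cite{LN}. Conti, Focardi and Iurlano \cite{CFI} asked which additional assumptions restore bounded variation. They showed that no condition on $e(u)$ alone does, by constructing a bounded function in $SBD\setminus BV$ with $e(u)=0$. Positive results are available if one also assumes $\Hn(J_u)<\infty$. In particular, Friedrich \cite{Friedrich} proved that bounded planar $SBD^2$ functions are in $SBV$, and Korn's inequality for functions with a small jump set was established in all dimensions in \cite{CCS}.

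In several models there is no bound on the size of the cracks, but their sign is prescribed. In the theory of masonry, or no-tension, materials of Anzellotti \cite{Anzellotti} and Giaquinta and Giusti \cite{GG}, the strain is the sum of an elastic part in $L^2$ and a positive semidefinite measure. The opposite sign occurs in the relaxed F\"oppl membrane theory of Conti, Maggi and M\"uller \cite{CMM}. Up to replacing $u$ by $-u$, in both cases
\begin{equation}\label{e:onesided}
Eu\ge -g\,\Id
\end{equation}
for a function $g\ge0$, in the sense that $\xi\cdot Eu\,\xi+g|\xi|^2$ is a nonnegative distribution for all $\xi\in\R^n$. For $u\in BD(\Omega)$ this means that $e(u)\ge-g\,\Id$ almost everywhere and $E^su\ge0$.

If $g$ is bounded, then $u+\|g\|_\infty x$ is monotone, and it is locally in $BV$ by a result of Alberti and Ambrosio \cite{AA}. Other gains of integrability under exact cone constraints are studied in \cite{GRS}, where the question of a constrained version of Ornstein's theorem is raised. For unbounded $g$ the link with monotone maps seems to be lost. Indeed, \eqref{e:onesided} bounds $(u(x)-u(y))\cdot(x-y)$ from below through the average of $g$ on the segment $[x,y]$, and the maximal operator over segments is unbounded on every $L^p$, $p<\infty$. The usual truncation arguments \cite{AF} rely instead on the Hardy--Littlewood maximal function, and their versions for the strain involve all of $|Eu|$. In this paper we overcome this difficulty and determine when \eqref{e:onesided} implies bounded variation.

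First, we prove that on a convex set \eqref{e:onesided} implies that $u+\lambda x$ is monotone outside a set of measure at most $c\|g\|_{L^1}/\lambda$ (Theorem~\ref{t:trunc}). The positive part of the strain does not enter the estimate. The exceptional set is obtained from the Kantorovich potentials of a sequence of transport problems.

Secondly, we deduce a multiplicative form of Korn's inequality (Theorem~\ref{t:korn}). For $u\in C_c^\infty(\R^n;\R^n)$ and $p,r\in(1,\infty)$ it reads
\begin{equation}\label{e:mult}
\|Wu\|_{L^q}\le c\,\|e(u)^+\|_{L^r}^{1/2}\,\|e(u)^-\|_{L^p}^{1/2},
\qquad \frac2q=\frac1r+\frac1p\ge1 .
\end{equation}
The case $r=p$ is the classical inequality for $1<p\le2$. At the endpoint $r=1$ the estimate holds with the weak $L^q$ norm on the left, and the exponent $q=2p/(p+1)$ is still larger than one.

Thirdly, we show that on a bounded Lipschitz domain every $u\in BD$ which satisfies \eqref{e:onesided} is in $BV$, provided that the decreasing rearrangement $g^*$ of $g$ obeys
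\begin{equation}\label{e:dini}
\int_0^1\Big(\int_0^s g^*(t)\,dt\Big)^{1/2}\frac{ds}{s}<\infty,
\end{equation}
see Theorem~\ref{t:bv}. This holds if $g\in L^p$ with $p>1$, or if $g\in L\log^\alpha L$ with $\alpha>2$. Both condition \eqref{e:dini} and the exponent $2p/(p+1)$ are optimal (Theorem~\ref{t:sharp}).

Finally, we determine all restrictions on the direction of $E^su$ which, together with $e(u)\in L^p$, force $u$ to be in $BV$ (Theorem~\ref{t:modes}). Consequences for the models above are collected in Section~\ref{s:discussion}.

\medskip
\noindent{\bf Notation.} We write $|E|$ for the Lebesgue measure of a set, $|A|$ for the Euclidean norm of a matrix, $A^\pm\ge0$ for the positive and negative part of a symmetric matrix, and $\xi\odot\eta:=(\xi\otimes\eta+\eta\otimes\xi)/2$. Unless stated otherwise, constants $c$ depend only on $n$.

A function $u\in BD$ is almost everywhere approximately differentiable in the $L^1$ sense \cite[Theorem~7.4]{ACD}. Hence its mollifications $u_\eps$ satisfy $Du_\eps\to\nabla u$ a.e. The symmetric part of $\nabla u$ is $e(u)$, and we call $w(u)$ the skew-symmetric part.

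For a function $f$, extended by zero to $\R^n$, we let $f^*$ be the decreasing rearrangement of $|f|$ and
\[
f^{**}(s):=\frac1s\int_0^sf^*dt=\frac1s\sup_{|E|=s}\int_E|f|\,dx .
\]
The map $f\mapsto f^{**}$ is subadditive, and $(f*\rho)^{**}\le\|\rho\|_{L^1}f^{**}$. We also use the inequalities $\int|f_1f_2|\le\int f_1^*f_2^*$ and, for $p>1$, $\|f^{**}\|_{L^p}\le\frac p{p-1}\|f\|_{L^p}$, see \cite{BeSh}.

\section{Monotonicity away from a small set}\label{s:trunc}

The aim of this section is the following truncation theorem, on which all our positive results rest.

\begin{theorem}\label{t:trunc}
Let $\Omega\subseteq\R^n$ be open and convex, and let $u\in L^1_{\rm loc}(\Omega;\R^n)$ satisfy $Eu\ge-g\,\Id$ with $0\le g\in L^1(\Omega)$. For every $\lambda>0$ there is a measurable set $G_\lambda\subseteq\Omega$ such that
\begin{equation}\label{e:mono}
(u(x)-u(y))\cdot(x-y)\ge-\lambda|x-y|^2\qquad\text{for all }x,y\in G_\lambda
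\end{equation}
and
\begin{equation}\label{e:bad}
|\Omega\setminus G_\lambda|\le\frac{2^{n+7}}{\lambda}\int_\Omega\Big(g-\frac\lambda2\Big)^+dx .
\end{equation}
\end{theorem}

If $u$ is smooth and $g$ is continuous, then for $x\ne y$
\begin{equation}\label{e:k}
k(x,y):=-\frac{(u(x)-u(y))\cdot(x-y)}{|x-y|^2}\le\int_0^1g((1-t)x+ty)\,dt .
\end{equation}
The next lemma halves an upper bound on $k$ by removing a set of controlled measure. The removed points are paired by an optimal transport plan, and the task is to show that the segments joining them cannot concentrate on a small set.

The proof borrows several ideas from the theory of optimal transport. Jacobian bounds along the interpolation of a plan go back to McCann \cite{McCann} and were used for transport densities in \cite{San09}. The rectifiability argument is a variant of the one in \cite{MPW}. Symmetric transport problems were related to monotone fields in \cite{GM}. In our situation segments may cross. We separate them by using the Kantorovich potential as an additional coordinate.

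\begin{lemma}\label{l:half}
Let $U\subseteq\R^n$ be open and convex, $u\in C^\infty(U;\R^n)$, and $0\le g\in C^0(U)$ with $e(u)\ge-g\,\Id$. Let $K\subset U$ be compact, with $g\le1$ on $K$ and $k(x,y)\le4$ for all distinct $x,y\in K$. Then there is a compact set $K'\subseteq K$ such that $k(x,y)\le2$ for all distinct $x,y\in K'$ and
\[
|K\setminus K'|\le2^{n+2}\int_Ug\,dx .
\]
\end{lemma}

\begin{proof}
We can assume $|K|>0$.

\emph{Step 1. The transport problem.} By \eqref{e:k} and the continuity of $g$, we have $k(x,y)<2$ if $x,y\in K$ are sufficiently close. Therefore $\kappa:=(k-2)^+$, extended by zero on the diagonal, is a symmetric Lipschitz function on $K\times K$. By Kantorovich duality \cite[Chapter~1]{San15} there are a positive measure $\pi$ on $K\times K$, both of whose marginals are the Lebesgue measure on $K$, and Lipschitz functions $\varphi_1,\varphi_2$ on $K$ such that
\[
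\varphi_1(x)+\varphi_2(y)\ge\kappa(x,y)\ \text{ on }K\times K,\qquad
\int\kappa\,d\pi=\int_K(\varphi_1+\varphi_2)\,dx .
\]
By symmetry $\varphi:=(\varphi_1+\varphi_2)/2$ satisfies $\varphi(x)+\varphi(y)\ge\kappa(x,y)$, with equality $\pi$-a.e. Taking $x=y$ gives $\varphi\ge0$. We set $K':=\{x\in K:\varphi(x)=0\}$. Then $k\le2$ for distinct points of $K'$, and it remains to estimate $|K\setminus K'|$.

We extend $h:=1+\varphi$ to a Lipschitz function on $\R^n$ and define
\[
d(x,y):=(u(x)-u(y))\cdot(x-y)+(h(x)+h(y))|x-y|^2 .
\]
Then $d\ge0$ on $K\times K$. Let $K_0\subseteq K$ be a Borel set of full measure consisting of density points of $K$ at which $h$ is differentiable, and let
\[
\Sigma:=\{(x,y)\in K_0\times K_0:\ x\ne y,\ d(x,y)=0\}.
\]
On $\Sigma$ we have $2\le h(x)+h(y)=k(x,y)\le4$, and in particular $h(x),h(y)\in[1,3]$. For $\pi$-a.e.\ $(x,y)$ with $x\notin K'$ we have $\kappa(x,y)=\varphi(x)+\varphi(y)>0$, and hence $(x,y)\in\Sigma$. Using \eqref{e:k},
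\begin{equation}\label{e:reduction}
|K\setminus K'|\le\pi(\Sigma)\le\frac12\int_\Sigma\int_0^1g((1-t)x+ty)\,dt\,d\pi(x,y).
\end{equation}
We shall estimate this integral by the area formula for the map
\[
F(x,y,t):=\big((1-t)x+ty,\ (1-t)h(x)+th(y)\big),
\]
which sends $\Sigma\times(0,1)$ into $U\times[1,3]$.

\emph{Step 2. A quadratic form.} On $\R^n\times\R\times\R^n\times\R$ we consider the quadratic form $\qq(z,\sigma,v,\ell):=z\cdot v-\sigma\ell$ and the associated symmetric bilinear form $\langle\cdot,\cdot\rangle$. We set
\[
\Gamma(x):=\big(x,\ |x|^2,\ u(x)+2h(x)x,\ h(x)\big).
\]
Expanding the products one finds $\qq(\Gamma(x)-\Gamma(y))=d(x,y)$ for all $x,y\in U$. Therefore, for $x\in K_0$ and $\xi\in\R^n$,
\begin{equation}\label{e:pos}
\qq(D\Gamma(x)\xi)=\xi\cdot e(u)(x)\xi+2h(x)|\xi|^2\ge|\xi|^2 .
\end{equation}
If in addition $y\in K$ and $d(x,y)=0$, then $d(\cdot,y)$ attains its minimum over $K$ at the density point $x$. Its differential vanishes there, which means
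\begin{equation}\label{e:orth}
\langle D\Gamma(x)\xi,\Gamma(y)-\Gamma(x)\rangle=0\qquad\text{for all }\xi\in\R^n .
\end{equation}

Fix $(x,y)\in\Sigma$. Let $\tau:=y-x$, let $R:=\Id-2\tau\otimes\tau/|\tau|^2$ be the reflection across $\tau^\perp$, and define $N\in\R^{n\times n}$ by
\[
\alpha\cdot N\beta:=2\langle D\Gamma(x)\alpha,D\Gamma(y)R\beta\rangle .
\]
For $\alpha,\beta\in\R^n$ and $\theta\in\R$ consider the vector
\[
V:=D\Gamma(x)\alpha+D\Gamma(y)R\beta+\theta(\Gamma(y)-\Gamma(x)).
\]
Applying \eqref{e:pos} and \eqref{e:orth} at $x$ and at $y$ we get $\qq(V)\ge|\alpha|^2+|\beta|^2+\alpha\cdot N\beta$. The first, second and last components of $V$ are
\begin{equation}\label{e:comp}
\begin{gathered}
z=\alpha+R\beta+\theta\tau,\qquad \sigma=(x+y)\cdot z-\tau\cdot(\alpha+\beta),\\
\ell=\nabla h(x)\cdot\alpha+\nabla h(y)\cdot R\beta+\theta(h(y)-h(x)).
\end{gathered}
\end{equation}
We conclude that
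\begin{equation}\label{e:key}
|\alpha|^2+|\beta|^2+\alpha\cdot N\beta\le\ell\;\tau\cdot(\alpha+\beta)\qquad\text{whenever }z=0 .
\end{equation}
Since $\alpha-R\alpha$ is parallel to $\tau$, for $\beta=-\alpha$ we can choose $\theta$ so that $z=0$. This gives
\begin{equation}\label{e:N}
\alpha\cdot N\alpha\ge2|\alpha|^2\qquad\text{for all }\alpha\in\R^n .
\end{equation}

\emph{Step 3. The map $F$ is at most two-to-one on $\Sigma\times(0,1)$.} We first claim that there are no three distinct points $x,y,y'\in K_0$ with $d(x,y)=d(x,y')=d(y,y')=0$. Otherwise $\qq$ would vanish on the span of $\Gamma(y)-\Gamma(x)$ and $\Gamma(y')-\Gamma(x)$, and in particular on
\[
V_0:=\frac{\Gamma(y)-\Gamma(x)}{|y-x|^2}-\frac{\Gamma(y')-\Gamma(x)}{|y'-x|^2}.
\]
The first component $\xi$ of $V_0$ is nonzero, because inversion with center $x$ is injective. The second component equals $2x\cdot\xi$. Hence the first two components of $V_0-D\Gamma(x)\xi$ vanish, and \eqref{e:pos} and \eqref{e:orth} lead to the contradiction
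\[
0=\qq(V_0-D\Gamma(x)\xi)=\qq(D\Gamma(x)\xi)>0 .
\]

Assume now that $F(x,y,t)=F(x',y',t')$. Then the first and the last component of $(1-t)\Gamma(x)+t\Gamma(y)-(1-t')\Gamma(x')-t'\Gamma(y')$ are zero, so that $\qq$ vanishes on this vector. Expanding, and using $d(x,y)=d(x',y')=0$, we obtain
\begin{multline*}
0=(1-t)(1-t')\,d(x,x')+(1-t)t'\,d(x,y')\\+t(1-t')\,d(y,x')+tt'\,d(y,y').
\end{multline*}
All four terms are nonnegative and must vanish. By the claim $\{x',y'\}=\{x,y\}$, and then $(x',y',t')$ is either $(x,y,t)$ or $(y,x,1-t)$.

\emph{Step 4. Rectifiability of $\Sigma$.} Fix $(x,y)\in\Sigma$, with $R$ and $N$ as in Step~2. For any $(x_i,y_i)\in\Sigma$, with $i$ running cyclically through $1,\dots,m$, we have
\[
0\le\sum_i\big(d(x_i,y_{i+1})-d(x_i,y_i)\big)
=2\sum_i\langle\Gamma(x_i)-\Gamma(x),\Gamma(y_i)-\Gamma(y_{i+1})\rangle .
\]
Suppose that $\Sigma$ contains points of the form $(x,y)+\eps(\xi_i,\eta_i)+o(\eps)$, $i=1,\dots,m$, along a common sequence $\eps\to0$. Dividing by $\eps^2$ we obtain
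\begin{equation}\label{e:cyc}
\sum_i\xi_i\cdot NR(\eta_i-\eta_{i+1})\ge0 .
\end{equation}
Taking $m=2$ and $(\xi_2,\eta_2)=0$ shows that $\xi\cdot NR\eta\ge0$ for every limit $(\xi,\eta)$ of unit secants of $\Sigma$ issuing from $(x,y)$. By \eqref{e:N}, no such limit lies in the $n$-plane $\{(\xi,-R\xi):\xi\in\R^n\}$. Thus, near each of its points, $\Sigma\subset\R^{2n}$ avoids an open cone around an $n$-plane through that point. A set with this property is contained in countably many $n$-dimensional Lipschitz graphs \cite[Theorem~2.61]{AFP}.

We can therefore write $\Sigma$ as a countable disjoint union of sets $\Phi_j(Z_j)$, where the $Z_j\subset\R^n$ are bounded Borel sets and the maps $\Phi_j=(X_j,Y_j):\R^n\to\R^{2n}$ are bi-Lipschitz onto their images. For every Borel set $Z\subseteq Z_j$ the marginal condition gives
\[
\pi(\Phi_j(Z))\le|X_j(Z)|\le\int_Z|\det DX_j|\,dp,
\]
and the same holds for $Y_j$. Hence the restriction of $\pi$ to $\Phi_j(Z_j)$ is the image under $\Phi_j$ of a measure $\rho_j\,dp$ on $Z_j$, with
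\begin{equation}\label{e:rho}
\rho_j\le\min\{|\det DX_j|,|\det DY_j|\}\qquad\text{a.e.\ in }Z_j .
\end{equation}

\emph{Step 5. The Jacobian.} The map $F_j(p,t):=F(\Phi_j(p),t)$ is locally Lipschitz on $\R^{n+1}$. We claim that
\begin{equation}\label{e:jac}
|\det DF_j(p,t)|\ge2^{-n-1}\rho_j(p)\quad\text{for a.e.\ }p\in Z_j\text{ and all }t\in(0,1).
\end{equation}
Let $p$ be a density point of $Z_j$ at which $\Phi_j$ is differentiable, \eqref{e:rho} holds and $\rho_j(p)>0$. We use the notation of Step~2 at $(x,y):=\Phi_j(p)$, and we set $P:=DX_j(p)$ and $T:=R\,DY_j(p)P^{-1}$.

Since $p$ is a density point, \eqref{e:cyc} holds for arbitrary $\xi_i\in\R^n$ and $\eta_i=RT\xi_i$. In other words, $S:=NT$ satisfies $\sum_i\xi_i\cdot S(\xi_i-\xi_{i+1})\ge0$ for all closed polygons. The case $m=2$ gives $\xi\cdot S\xi\ge0$. Passing to the limit along inscribed polygons gives $\oint\gamma\cdot S\gamma'\le0$ for every smooth closed curve $\gamma$. Choosing the unit circles in the coordinate planes, with both orientations, we see that $S$ is symmetric.

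If $Tv=\mu v$ with $v\in\mathbb C^n\setminus\{0\}$, then $\mu\,(\bar v\cdot Nv)=\bar v\cdot Sv\ge0$, and $\bar v\cdot Nv$ has positive real part by \eqref{e:N}. Therefore $\mathrm{Re}\,\mu\ge0$ and $|1-t+t\mu|\ge\max\{1-t,t|\mu|\}$. Taking the product over the eigenvalues, we find for $C:=(1-t)\Id+tT$
\begin{equation}\label{e:detC}
|\det P|\,|\det C|\ge\max\{(1-t)^n|\det P|,\ t^n|\det DY_j(p)|\}\ge2^{-n}\rho_j(p).
\end{equation}

By the chain rule $DF_j(p,t)(P^{-1}\xi,\theta)=(z,\ell)$, where $z$ and $\ell$ are given by \eqref{e:comp} with $\alpha=(1-t)\xi$ and $\beta=tT\xi$. We can write
\[
z=C\xi+\theta'\tau,\qquad\theta':=\theta-2\tau\cdot\beta/|\tau|^2 .
\]
The linear map $(\xi,\theta)\mapsto(z,\theta')$ has determinant $\det C\neq0$. The determinant of the linear map $(z,\theta')\mapsto(z,\ell)$ is the value $\ell_0$ of $\ell$ for $z=0$ and $\theta'=1$. For this choice $\alpha+\beta=C\xi=-\tau$ and $\alpha\cdot N\beta=t(1-t)\,\xi\cdot S\xi\ge0$, so that \eqref{e:key} yields
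\[
\tfrac12|\tau|^2\le|\alpha|^2+|\beta|^2\le-\ell_0|\tau|^2 .
\]
Thus $|\ell_0|\ge1/2$, which together with \eqref{e:detC} proves \eqref{e:jac}.

To conclude, set $\tilde g(z,\ell):=g(z)$. By \eqref{e:reduction}, \eqref{e:jac}, the area formula and Step~3,
\[
|K\setminus K'|\le2^{n}\sum_j\int_{Z_j\times(0,1)}\tilde g(F_j)\,|\det DF_j|
\le2^{n+1}\int_{U\times[1,3]}\tilde g=2^{n+2}\int_Ug .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:trunc}]
It suffices to find $G_\lambda$ satisfying \eqref{e:mono} and $|\Omega\setminus G_\lambda|\le2^{n+6}\|g\|_{L^1}/\lambda$. Indeed, \eqref{e:bad} follows by applying this to $u+\lambda x/2$, $(g-\lambda/2)^+$ and $\lambda/2$.

Assume first that $u$ and $g$ are smooth on an open convex set $U$, and let $K\subset U$ be compact. On $K\cap\{g\le\lambda/2\}$ we have $k\le2^J\lambda$ for some integer $J\ge1$. Starting from this set we apply Lemma~\ref{l:half} to $u/\mu_j$ and $g/\mu_j$, with $\mu_j:=2^{j-1}\lambda$, successively for $j=J-1,\dots,0$. We arrive at a compact set on which $k\le\lambda$. The part of $K$ which has been removed has measure at most
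\[
\Big(\frac2\lambda+2^{n+2}\sum_{j\ge0}\frac1{\mu_j}\Big)\int_Ug\,dx\le\frac{2^{n+5}}\lambda\int_Ug\,dx .
\]

In the general case we apply this to the mollifications $u_{\eps_i}$ and $g_{\eps_i}$, $\eps_i\to0$, on the convex sets $U_i:=\{x\in\Omega:\dist(x,\partial\Omega)>\eps_i\}$, with compact sets $K_i\subset U_i$ increasing to $\Omega$. We obtain sets $B_i\subseteq K_i$ with $|B_i|\le m:=2^{n+5}\|g\|_{L^1}/\lambda$ such that $u_{\eps_i}$ satisfies \eqref{e:mono} on $K_i\setminus B_i$.

By weak compactness in $L^2$ and Mazur's lemma, there are convex combinations $\vartheta_j$ of $\{\chi_{B_i}:i\ge j\}$ which converge a.e.\ to a function $\vartheta$ with $\int\vartheta\le m$. Let $G_\lambda$ be the set of points where $u_{\eps_i}(x)\to u(x)$ and $\vartheta_j(x)\to\vartheta(x)<1/2$. Then $|\Omega\setminus G_\lambda|\le2m$. If $x,y\in G_\lambda$, then $\vartheta_j(x)+\vartheta_j(y)<1$ for large $j$. Hence there are arbitrarily large $i$ for which both $x$ and $y$ belong to $K_i\setminus B_i$, and \eqref{e:mono} follows in the limit.
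\end{proof}

\begin{remark}\label{r:pointwise}
Let $H(x):=\inf\{2^j: j\in\Z,\ x\in G_{2^i}\text{ for all integers }i\ge j\}$. Then, for $x\neq y$,
\[
(u(x)-u(y))\cdot(x-y)\ge-\max\{H(x),H(y)\}\,|x-y|^2,
\]
and $|\{H>2^j\}|\le c\,2^{-j}\int(g-2^{j-1})^+dx$. Multiplying by $2^{jp}$ and summing over $j$ gives $\|H\|_{L^p}\le c(n,p)\|g\|_{L^p}$ for $1<p<\infty$. In this sense $H$ replaces the maximal function of $g$.
\end{remark}

\section{A multiplicative Korn inequality}\label{s:korn}

We now combine the truncation with the integration by parts which proves Korn's inequality in $L^2$.

\begin{theorem}\label{t:korn}
Let $u\in C_c^\infty(\R^n;\R^n)$, $a:=\tr e(u)^+$ and $b:=\tr e(u)^-$. Then for all $s>0$
\begin{equation}\label{e:rearr}
w(u)^*(s)^2\le c\Big(a^{**}(s)\,b^{**}(s)+\frac1s\int_s^\infty a^*b^*\,dt\Big).
\end{equation}
In particular,
\begin{equation}\label{e:endpoint}
w(u)^*(s)^2\le c\,\|e(u)^+\|_{L^1}\,\frac{b^{**}(s)}s ,
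\end{equation}
and \eqref{e:mult} holds for all $p,r\in(1,\infty)$ with $1/r+1/p\ge1$, with a constant depending only on $n$, $p$ and $r$.
\end{theorem}

\begin{proof}
For $v\in C_c^\infty(\R^n;\R^n)$ integration by parts gives $\int\tr(Dv\,Dv)=\int(\dive v)^2$. Since $|A^\pm|\le\tr A^\pm$, it follows that
\begin{equation}\label{e:null}
\int|w(v)|^2=\int\big(|e(v)|^2-(\tr e(v))^2\big)\le2\int\tr e(v)^+\,\tr e(v)^- .
\end{equation}

Fix $s>0$ and call $\Psi(s)$ the expression in brackets in \eqref{e:rearr}. We can assume $u\ne0$, so that $\int a=\int b>0$. Replacing $u$ by $-u$ if necessary, we can also assume $b^{**}(s)\le a^{**}(s)$. We apply Theorem~\ref{t:trunc} on $\R^n$ with $g:=b$ and $\lambda:=2b^{**}(s)$. Since $\int(b-\lambda/2)^+\le\int_0^sb^*=s\lambda/2$, the set $G:=G_\lambda$ satisfies $|\R^n\setminus G|\le c_0s$, with $c_0:=2^{n+6}$. If the distance of $x$ from the support of $u$ exceeds $\|u\|_\infty/\lambda$, the inequality in \eqref{e:mono} holds for every $y\in\R^n$. Adding these points to $G$, we can assume that $\R^n\setminus G$ is bounded.

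The map $u+\lambda x$ is monotone on $G$ and has a maximal monotone extension. In the interior of the convex hull of its domain, which here is $\R^n$, a maximal monotone map is everywhere defined, single-valued almost everywhere, and locally of bounded variation \cite[Sections~1, 2 and 5]{AA}. Subtracting $\lambda x$ we obtain $v\in BV(\R^n;\R^n)$ with compact support such that $Ev\ge-\lambda\Id$ and $v=u$ a.e.\ in $G$. Its mollifications satisfy $e(v_\eps)\ge-\lambda\Id$, and $Dv_\eps\to\nabla v=Du$ a.e.\ in $G$. In particular $b\le\Lambda:=n\lambda$ a.e.\ in $G$.

For a symmetric matrix $A\ge-\lambda\Id$ we have $\tr A^-\le\Lambda$ and $\tr A^+\le\tr A+\Lambda$, so that
\[
\psi(A):=\Lambda(\tr A+\Lambda)-\tr A^+\tr A^-\ge0 .
\]
Let $B$ be a ball which contains $\R^n\setminus G$ and the supports of $u$ and of $v_\eps$, $\eps<1$. From \eqref{e:null} and $\int\dive v_\eps=0$ we get
\[
\int_B\Big(\frac12|w(v_\eps)|^2+\psi(e(v_\eps))\Big)dx\le\Lambda^2|B| .
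\]
The integrand is nonnegative. We restrict the integral to $B\cap G$, apply Fatou's lemma and use $\int\dive u=0$. The result is
\[
\frac12\int_G|w(u)|^2dx\le\int_Gab\,dx+\Lambda\int_{\R^n\setminus G}\dive u\,dx+\Lambda^2|\R^n\setminus G| .
\]
The first term on the right is at most
\[
\int_0^\infty a^*\min\{b^*,\Lambda\}\,dt\le\Lambda s\,a^{**}(s)+\int_s^\infty a^*b^*dt .
\]
The second is at most $c_0\Lambda s\,a^{**}(s)$, because $\dive u\le a$. The third is at most $c\,s\,a^{**}(s)b^{**}(s)$, because $b^{**}(s)\le a^{**}(s)$. Therefore $\int_G|w(u)|^2\le c\,s\Psi(s)$, and Chebyshev's inequality gives
\[
w(u)^*((c_0+1)s)^2\le c\,\Psi(s).
\]
For $m\ge1$ we have $f^{**}(s/m)\le mf^{**}(s)$, and consequently $\Psi(s/m)\le2m^3\Psi(s)$. This proves \eqref{e:rearr}.

Inequality \eqref{e:endpoint} follows from $sa^{**}(s)\le\|a\|_{L^1}$ and $\int_s^\infty a^*b^*\le b^*(s)\|a\|_{L^1}$.

For $q=2$, \eqref{e:mult} is a consequence of \eqref{e:null} and H\"older's inequality. Let $\theta:=q/2<1$. The function $f:=a^{**}b^{**}$ is nonincreasing, and hence $\Psi(s)\le2\sum_{j\ge0}2^jf(2^js)$. By the subadditivity of $t\mapsto t^\theta$ and the inequalities of H\"older and Hardy,
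\[
\int_0^\infty\Psi^\theta ds\le2\sum_{j\ge0}2^{j(\theta-1)}\int_0^\infty f^\theta ds\le c(p,r)\big(\|a\|_{L^r}\|b\|_{L^p}\big)^\theta .\qedhere
\]
\end{proof}

\section{$BD$ functions with controlled compression have bounded variation}\label{s:bv}

In this section we pass to functions of bounded deformation without boundary conditions. For $g\in L^1(\Omega)$ and $q\in[1,2)$ we set
\[
I_q(g):=\int_0^{|\Omega|}\Big(\frac{g^{**}(s)}s\Big)^{q/2}ds .
\]
For bounded $\Omega$, condition \eqref{e:dini} is equivalent to $I_1(g)<\infty$.

\begin{theorem}\label{t:bv}
Let $\Omega\subset\R^n$ be a bounded connected Lipschitz open set, and let $u\in BD(\Omega)$ satisfy $Eu\ge-g\,\Id$, where $g\ge0$ and $I_1(g)<\infty$. Then $u\in BV(\Omega;\R^n)$ and $Du=Eu+w(u)\Ln$. There is a skew-symmetric matrix $A$ such that
\begin{equation}\label{e:global}
\int_\Omega|w(u)-A|\,dx\le c(\Omega)\Big(|Eu|(\Omega)+|Eu|(\Omega)^{1/2}I_1(g)\Big).
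\end{equation}
If $u\in SBD(\Omega)$, then $u\in SBV(\Omega;\R^n)$. Moreover:
\begin{itemize}
\item[(i)] if $I_q(g)<\infty$ for some $q\in(1,2)$, then $w(u)\in L^q_{\rm loc}(\Omega)$;
\item[(ii)] if $g\in L^p(\Omega)$ with $1<p<\infty$, then $w(u)$ is locally in weak $L^{2p/(p+1)}$.
\end{itemize}
\end{theorem}

\begin{remark}
If $g\log^\alpha(e+g)\in L^1(\Omega)$, then for $s<1/2$
\[
\int_0^sg^*dt\le s^{1/2}+\int_{\{g>s^{-1/2}\}}g\,dx\le c(g,\alpha)\log^{-\alpha}(1/s).
\]
Hence $I_1(g)<\infty$ if $\alpha>2$, and in particular if $g\in L^p(\Omega)$ for some $p>1$.
\end{remark}

The proof uses two lemmas. The first one localizes \eqref{e:endpoint}. We denote by $tQ$ the cube concentric with $Q$ and $t$ times as large.

\begin{lemma}\label{l:local}
Let $Q$ be an open cube, and let $u\in BD(2Q)$ satisfy $Eu\ge-g\,\Id$ with $0\le g\in L^1(2Q)$. Set $m:=|Eu|(2Q)$. There is a skew-symmetric matrix $A_Q$ such that
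\begin{equation}\label{e:local}
\big((w(u)-A_Q)\chi_Q\big)^*(s)^2\le c\,\frac ms\Big(g^{**}(s)+\frac m{|Q|}\Big)\qquad\text{for all }s>0.
\end{equation}
If $g$ satisfies \eqref{e:dini}, then $Wu=w(u)\Ln$ in $Q$.
\end{lemma}

\begin{proof}
By scaling we can assume $Q=(-1,1)^n$. By the Korn--Poincar\'e inequality in $BD$ \cite{Temam}, after subtracting an affine map with skew-symmetric gradient $A_Q$ we have
\begin{equation}\label{e:kp}
\|u\|_{L^{n/(n-1)}(2Q)}\le c\,m .
\end{equation}
Let $u_\eps$ and $g_\eps$ be the mollifications at scale $\eps<1/4$, so that $e(u_\eps)\ge-g_\eps\Id$ in $\frac74Q$. For $x\in\frac54Q$, $\nu\in S^{n-1}$ and $r\in(\frac14,\frac12)$, integration along a segment gives
\[
(u_\eps(x)\cdot\nu)^+\le|u_\eps(x+r\nu)|+\int_0^{1/2}g_\eps(x+t\nu)\,dt .
\]
Integrating over $r$ and $\nu$ we obtain
\begin{equation}\label{e:potential}
|u_\eps(x)|\le c\,m+c\int_{B_{1/2}}\frac{g_\eps(x+z)}{|z|^{n-1}}\,dz .
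\end{equation}

Fix $\zeta\in C_c^\infty(\frac54Q;[0,1])$ with $\zeta=1$ on $Q$, and set $v:=\zeta u_\eps$. Then $\|e(v)\|_{L^1}\le c\,m$ and $b:=\tr e(v)^-\le c(g_\eps+|u_\eps|)\chi_{\frac54Q}$. The kernel in \eqref{e:potential} is integrable, and therefore $b^{**}\le c(g^{**}+m)$. By \eqref{e:endpoint}, the square of $(w(u_\eps)\chi_Q)^*$ is bounded by the right-hand side of \eqref{e:local}, uniformly in $\eps$. Since $w(u_\eps)\to w(u)$ a.e., \eqref{e:local} follows.

If \eqref{e:dini} holds, the square root of this bound is integrable near $s=0$. Then the functions $w(u_\eps)$ are equi-integrable on $Q$ and converge to $w(u)$ in $L^1(Q)$. They also converge to $Wu$ as distributions, which proves the last assertion.
\end{proof}

The second lemma is a standard covering argument, used for example in \cite{FJM}. We fix a Whitney covering of $\Omega$ by open cubes $Q_j$ of side $r_j$. By this we mean that the cubes $\frac12Q_j$ cover $\Omega$, that the cubes $2Q_j\subset\Omega$ have bounded overlap, and that $\dist(\cdot,\partial\Omega)$ is comparable to $r_j$ on $Q_j$.

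\begin{lemma}\label{l:patch}
Let $\Omega$ be a bounded connected Lipschitz open set, $f\in L^1_{\rm loc}(\Omega;\R^d)$ and $A_j\in\R^d$. Then there is $A\in\R^d$ such that
\[
\int_\Omega|f-A|\,dx\le c(\Omega)\sum_j\int_{Q_j}|f-A_j|\,dx .
\]
\end{lemma}

\begin{proof}
Let $M$ be the sum on the right, which we assume to be finite. Take a partition of unity $\zeta_j\in C_c^\infty(Q_j;[0,1])$ with $|\nabla\zeta_j|\le c/r_j$, and set $\tilde f:=\sum_j\zeta_jA_j$. Then $\|f-\tilde f\|_{L^1}\le M$ and $D\tilde f=\sum_j(A_j-f)\otimes\nabla\zeta_j$. The weighted Poincar\'e inequality on Lipschitz domains \cite{BoSt,DD} gives
\[
\min_A\int_\Omega|\tilde f-A|\,dx\le c(\Omega)\int_\Omega\dist(x,\partial\Omega)|D\tilde f|\,dx\le c(\Omega)M .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:bv}]
Lemma~\ref{l:local} shows that $Wu=w(u)\Ln$ in $\Omega$. It also proves (i) and, since $g^{**}(s)\le s^{-1/p}\|g\|_{L^p}$, it proves (ii).

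Set $m_j:=|Eu|(2Q_j)$ and $\Theta_j(\sigma):=\int_0^{\sigma|Q_j|}(g\chi_{2Q_j})^*dt$. Integrating the square root of \eqref{e:local} over $s=\sigma|Q_j|\in(0,|Q_j|)$ we get
\[
\int_{Q_j}|w(u)-A_{Q_j}|\,dx\le c\,m_j+c\int_0^1\big(m_j\Theta_j(\sigma)\big)^{1/2}\frac{d\sigma}\sigma .
\]
The number $\Theta_j(\sigma)$ is the integral of $g$ over a subset of $2Q_j$ of measure $\sigma|Q_j|$. These subsets have bounded overlap, and their union has measure at most $c\,\sigma|\Omega|$. Hence $\sum_j\Theta_j(\sigma)\le c\int_0^{\sigma|\Omega|}g^*dt$. Since $\sum_jm_j\le c|Eu|(\Omega)$, the Cauchy--Schwarz inequality yields
\[
\sum_j\int_{Q_j}|w(u)-A_{Q_j}|\,dx\le c\,|Eu|(\Omega)+c\,|Eu|(\Omega)^{1/2}I_1(g).
\]
Lemma~\ref{l:patch}, applied in the space of skew-symmetric matrices, gives \eqref{e:global}. Thus $Du=Eu+w(u)\Ln$ is a bounded measure. Its singular part is $E^su$, which is concentrated on $J_u$ if $u\in SBD(\Omega)$.
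\end{proof}

\section{The integrability conditions are optimal}\label{s:sharp}

We show that none of the conditions $I_q(g)<\infty$ in Theorem~\ref{t:bv} can be weakened.

\begin{theorem}\label{t:sharp}
Let $q\in[1,2)$, and let $\gamma:(0,1)\to[0,\infty)$ be nonincreasing and integrable, with
\[
\int_0^1\Big(\frac{\gamma^{**}(s)}s\Big)^{q/2}ds=\infty .
\]
Then there are a continuous $u\in BD_{\rm loc}(\R^n)$, affine outside $Q:=(0,1)^n$, and a function $g\ge0$, vanishing outside $Q$, such that $Eu\ge-g\,\Id$, $g^{**}\le\gamma^{**}$ and $w(u)\notin L^q(Q)$. For $q=1$, in particular, $u\notin BV_{\rm loc}(\R^n;\R^n)$.
\end{theorem}

\begin{example}\label{ex:sharp}
The inequality $g^{**}\le\gamma^{**}$ implies that $g$ belongs to every Orlicz space which contains $\gamma$. Write $L:=\log(1/s)$, and set $\gamma=0$ outside a small neighborhood of zero. The choice $\gamma(s)=1/(sL^3\log^2L)$ shows that $g\in L\log^2L$ does not imply $u\in BV_{\rm loc}$. For $1<p<\infty$, the choice $\gamma(s)=s^{-1/p}/L$ shows that $g\in L^p$ does not imply $w(u)\in L^{2p/(p+1)}_{\rm loc}$.
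\end{example}

The construction adapts the staircase laminate of Conti, Faraco and Maggi \cite{CFM}, in the form used in \cite{CFI}. A laminate of finite order with barycenter $F$ is a measure $\sum_i\lambda_i\delta_{F_i}$ obtained from $\delta_F$ by finitely many splittings along rank-one segments. We need the following fact \cite[Lemma~3.2]{MS}. Given such a laminate, a bounded open set $\omega$ and $\delta>0$, there are disjoint open sets $\omega_i\subset\omega$ and a Lipschitz map $\phi:\R^n\to\R^n$ vanishing outside $\omega$ such that
\begin{equation}\label{e:lam}
|\omega_i|=\lambda_i|\omega|,\qquad\|\phi\|_\infty\le\delta,\qquad|F+D\phi-F_i|\le\delta\ \text{ a.e.\ in }\omega_i .
\end{equation}

\begin{lemma}\label{l:stair}
For $k\ge0$ let $A_k$ and $S_k$ be symmetric matrices with $A_{k+1}=2A_k-S_k$ and $A_k-S_k=\xi_k\odot\eta_k$, where $\xi_k$ and $\eta_k$ are linearly independent. Set $B_k:=(\xi_k\otimes\eta_k-\eta_k\otimes\xi_k)/2$. For every open cube $Q$ there are open sets $Q=\Omega_0\supset\Omega_1\supset\cdots$ with $|\Omega_k|=2^{-k}|Q|$ and Lipschitz maps $u_k:\R^n\to\R^n$, with $u_0(x)=A_0x$, such that:
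\begin{itemize}
\item[(i)] $u_{k+1}=u_k$ outside $\Omega_k$ and $\|u_{k+1}-u_k\|_\infty\le2^{-k-1}$;
\item[(ii)] $|Du_k-A_k|\le1-2^{-k}$ a.e.\ in $\Omega_k$;
\item[(iii)] $|e(u_{k+1})-S_k|\le1$ and $|w(u_{k+1})|\ge|B_k|-1$ a.e.\ in $\Omega_k\setminus\Omega_{k+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
With $C_k:=\frac12\xi_k\otimes\eta_k+\eta_k\otimes\xi_k$ we have
\[
\xi_k\odot\eta_k=\tfrac13B_k+\tfrac23C_k,\qquad C_k=\tfrac34(2\xi_k\odot\eta_k)+\tfrac14(-2B_k).
\]
The first splitting has direction $\eta_k\otimes\xi_k$ and the second has direction $\xi_k\otimes\eta_k$. Hence $\frac13\delta_{S_k+B_k}+\frac16\delta_{S_k-2B_k}+\frac12\delta_{A_{k+1}}$ is a laminate with barycenter $A_k$. We apply \eqref{e:lam} with $\omega=\Omega_k$ and $\delta=2^{-k-1}$, set $u_{k+1}:=u_k+\phi$, and let $\Omega_{k+1}$ be the set corresponding to $A_{k+1}$. The assertions follow by induction.
\end{proof}

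\begin{proof}[Proof of Theorem~\ref{t:sharp}]
The assumption forces $\gamma$ to be unbounded, so that $b_k:=\gamma^{**}(2^{-k})$ is strictly increasing. The number $c_k:=2b_k-b_{k+1}$ is the average of $\gamma$ over $(2^{-k-1},2^{-k})$. We apply Lemma~\ref{l:stair} with
\[
A_k:=2^ke_1\otimes e_1-b_k\,e_2\otimes e_2,\qquad S_k:=-c_k\,e_2\otimes e_2,
\]
and $\xi_k,\eta_k:=2^{k/2}e_1\pm(b_{k+1}-b_k)^{1/2}e_2$. Then $|B_k|^2=2^{k+1}(b_{k+1}-b_k)$.

The maps $u_k$ converge uniformly to a continuous map $v$. Since
\[
\int_Q|e(u_k)|\,dx\le1+\sum_{j<k}2^{-j-1}c_j+2^{-k}(2^k+b_k)=2+\|\gamma\|_{L^1},
\]
we have $v\in BD_{\rm loc}(\R^n)$. Let $g:=c_k$ on $\Omega_k\setminus\Omega_{k+1}$ and $g:=0$ elsewhere. The function $s\mapsto\int_0^sg^*$ is the piecewise affine interpolation of the concave function $s\mapsto\int_0^s\gamma$ at the points $2^{-k}$, and therefore $g^{**}\le\gamma^{**}$. Moreover,
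\[
e(u_k)\ge-(g+1+b_0+b_k\chi_{\Omega_k})\,\Id\quad\text{in }\R^n,
\qquad b_k|\Omega_k|=\int_0^{2^{-k}}\gamma\,dt\to0 .
\]
Hence $u:=v+(1+b_0)x$ satisfies $Eu\ge-g\,\Id$.

Outside $\Omega_{k+1}$ we have $v=u_{k+1}$, and thus $w(u)=w(u_{k+1})$ a.e. With $\theta:=q/2<1$ we obtain
\begin{equation}\label{e:lower}
\int_Q(1+|w(u)|)^qdx\ge\sum_k2^{-(k+1)(1-\theta)}(b_{k+1}-b_k)^\theta .
\end{equation}
The assumption on $\gamma$ means that $\sum_k2^{-k(1-\theta)}b_k^\theta=\infty$. Inserting $b_k^\theta\le b_0^\theta+\sum_{j<k}(b_{j+1}-b_j)^\theta$ and exchanging the order of summation, we see that the series in \eqref{e:lower} diverges as well.
\end{proof}

\section{Crack modes which force bounded variation}\label{s:modes}

By a theorem of De Philippis and Rindler \cite{DPR}, for every $u\in BD(\Omega)$ the density $dE^su/d|E^su|$ takes values in
\[
\mathcal S:=\{\xi\odot\eta:\ \xi,\eta\in\R^n,\ |\xi\odot\eta|=1\}.
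\]
On the jump set it is a positive multiple of $[u]\odot\nu$, where $\nu$ is the normal, and it describes the mode of the crack. The matrices $\nu\otimes\nu$ correspond to pure opening. The next result settles the relation with $BV$ for every pointwise restriction on this density.

\begin{theorem}\label{t:modes}
Let $\Omega\subset\R^n$ be a bounded connected Lipschitz open set, $p\in(1,\infty]$ and $\mathcal D\subseteq\mathcal S$. The set
\[
X_{\mathcal D}:=\Big\{u\in BD(\Omega):\ e(u)\in L^p,\ \frac{dE^su}{d|E^su|}\in\mathcal D\ \ |E^su|\text{-a.e.}\Big\}
\]
is contained in $BV(\Omega;\R^n)$ if and only if one of the following holds:
\begin{itemize}
\item[(a)] $\mathcal D\subseteq\{\nu\otimes\nu:\nu\in S^{n-1}\}$;
\item[(b)] $\mathcal D\subseteq\{-\nu\otimes\nu:\nu\in S^{n-1}\}$;
\item[(c)] $\mathcal D=\{\nu\otimes\nu,-\nu\otimes\nu\}$ for a single $\nu\in S^{n-1}$.
\end{itemize}
In all other cases there is $u\in X_{\mathcal D}\cap SBD(\Omega)$ with compact support such that $u$ and $e(u)$ are bounded and $\nabla u\notin L^1$.
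\end{theorem}

For the counterexample we need to convert a constant strain into jumps of a prescribed mode. The following variant of the piecewise constant approximation in \cite{CFI} creates no other jumps.

\begin{lemma}\label{l:jumps}
Let $\omega$ be a bounded open set and $\xi,\eta\in\R^n\setminus\{0\}$. There is $v\in SBV(\R^n;\R^n)$, vanishing outside $\omega$, such that $|v|\le1$ and $|\nabla v+\xi\otimes\eta|\le1$ a.e.\ in $\omega$, and $D^sv=\xi\otimes\eta\,\mu$. Here $\mu$ is a positive measure of mass at most $2|\omega|$, absolutely continuous with respect to $\Hn$ on countably many hyperplanes orthogonal to $\eta$.
\end{lemma}

\begin{proof}
Let $\zeta_j\in C_c^\infty(\omega;[0,1])$, $j\ge1$, be a locally finite partition of unity on $\omega$. With $\varsigma(t):=\lfloor t\rfloor-t$ we set
\[
v(x):=\xi\sum_j\eps_j\,\zeta_j(x)\,\varsigma(\eta\cdot x/\eps_j).
\]
The derivative of the $j$-th term is
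\[
\big(-\zeta_j\,\xi\otimes\eta+\eps_j\varsigma(\eta\cdot x/\eps_j)\,\xi\otimes\nabla\zeta_j\big)\Ln+\zeta_j\,\xi\otimes\eta\,\mu_j,
\]
where $\mu_j$ is $\eps_j/|\eta|$ times the restriction of $\Hn$ to $\{\eta\cdot x\in\eps_j\Z\}$. As $\eps_j\to0$, this measure converges weakly to $\Ln$. We can thus choose $\eps_j$ so that $\int\zeta_j\,d\mu_j\le2\int\zeta_j\,dx$ and $\eps_j|\xi|(1+\|\nabla\zeta_j\|_\infty)\le2^{-j}$. The series then converges in the $BV$ norm and has the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:modes}]
In cases (a) and (b) it suffices to apply Theorem~\ref{t:bv} to $u$ or to $-u$, with $g=|e(u)|$.

In case (c) we can assume $\nu=e_1$ and $1<p<n/(n-1)\le 2$. For $v\in C_c^\infty(\R^n;\R^n)$ let
\[
f:=|e(v)-e_{11}(v)\,e_1\otimes e_1|,\qquad M:=\|e_{11}(v)\|_{L^1}+\|f\|_{L^p}.
\]
Let $P:=\diag(\delta,1,\dots,1)$ with $\delta\in(0,1]$. We apply \eqref{e:rearr} to the field $x\mapsto Pv(Px)$. The inequality is unchanged if the Lebesgue measure is multiplied by a constant, and hence it holds for the rotation $Pw(v)P$ and the strain $Pe(v)P$. We have $|Pw(v)P|\ge\delta|w(v)|$ and $|Pe(v)P|\le\delta^2|e_{11}(v)|+f$, so that the corresponding functions $a^{**}(s)$ and $b^{**}(s)$ are bounded by $cM(\delta^2s^{-1}+s^{-1/p})$. Since $p<2$, we obtain
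\[
\delta\,w(v)^*(s)\le c(n,p)\,M\big(\delta^2s^{-1}+s^{-1/p}\big).
\]
For $s\le1$ the choice $\delta=s^{(p-1)/(2p)}$ gives $w(v)^*(s)\le c(n,p)Ms^{-(p+1)/(2p)}$, which is integrable near zero.

Given $u\in X_{\mathcal D}$, we use this bound for $v=\zeta u_\eps$ as in the proof of Lemma~\ref{l:local}. For $Q=(-1,1)^n$, \eqref{e:kp} gives $M\le c(|Eu|(2Q)+\|e(u)\|_{L^p(2Q)})$. By equi-integrability $Wu=w(u)\Ln$, and after scaling
\[
\int_{Q_j}|w(u)-A_{Q_j}|\,dx\le c(n,p)\big(|Eu|(2Q_j)+|Q_j|^{1-1/p}\|e(u)\|_{L^p(2Q_j)}\big)
\]
on each Whitney cube. The sum over $j$ is finite by H\"older's inequality, and Lemma~\ref{l:patch} shows that $u\in BV(\Omega;\R^n)$.

Assume now that (a), (b) and (c) all fail. Then either $\mathcal D$ contains a matrix $\xi\odot\eta$ with $\xi,\eta$ linearly independent, or it contains $\nu\otimes\nu$ and $-\nu'\otimes\nu'$ with $\nu,\nu'$ linearly independent. The sum of the last two matrices is $(\nu+\nu')\odot(\nu-\nu')$. In both cases we obtain a matrix $A=\xi\odot\eta$, with $\xi,\eta$ linearly independent, which is the sum of at most two elements of $\mathcal D$. Let $B\ne0$ be the skew-symmetric part of $\xi\otimes\eta$.

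Given a cube $Q$, we apply Lemma~\ref{l:stair} with $A_k=2^kA$, $S_k=0$ and $B_k=2^kB$. Fix $k$. For each of the at most two summands of $2^kA$ we take the function provided by Lemma~\ref{l:jumps} on $\Omega_k$, and we add these functions to $u_k-Ax$. The resulting map $z_{Q,k}\in SBV(\R^n;\R^n)$ vanishes outside $Q$ and satisfies
\[
|z_{Q,k}|\le3,\qquad|e(z_{Q,k})|\le|A|+3,\qquad|E^sz_{Q,k}|(\R^n)\le4|Q| .
\]
The density of its singular strain takes values in $\mathcal D$, because in the case of two summands the two jump sets have different normals. By Lemma~\ref{l:stair}(iii),
\[
\int_Q|w(z_{Q,k})|\,dx\ge\sum_{j<k}2^{-j-1}|Q|\,(2^j|B|-1)\ge\Big(\frac k2|B|-1\Big)|Q| .
\]
Finally, we choose infinitely many disjoint open cubes $Q^i$ in a compact subset of $\Omega$ and integers $k_i\ge1/|Q^i|$. The series $u:=\sum_iz_{Q^i,k_i}$ converges in the $BD$ norm to an element of $X_{\mathcal D}\cap SBD(\Omega)$. Both $u$ and $e(u)$ are bounded, and $\int_\Omega|w(u)|\,dx=\infty$.
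\end{proof}

\section{Discussion}\label{s:discussion}

The displacements of finite energy of a no-tension body \cite{Anzellotti,GG} are $BD$ functions which satisfy \eqref{e:onesided} with $g\in L^2$. By Theorem~\ref{t:bv}, on a bounded Lipschitz domain all of them have bounded variation, with no assumption of minimality. Their rotation has no singular part and belongs locally to weak $L^{4/3}$, in every dimension. Example~\ref{ex:sharp} shows that $L^{4/3}$ is not attained in general. The positive assertions also apply to the in-plane displacement $u\in BD$ of a relaxed F\"oppl membrane with deflection $v$ \cite{CMM}. Indeed, finite energy bounds $Eu+\frac12\nabla v\otimes\nabla v$, and therefore $Eu$, from above by an $L^2$ function.

For the question raised in \cite{CFI}, Theorem~\ref{t:modes} shows that a restriction on the mode of the cracks can replace the bound on their area. A function in $SBD$ with $e(u)\in L^p$, $p>1$, whose cracks open in the normal direction is in $SBV$, even if it is unbounded and $\Hn(J_u)=\infty$. The conclusion fails as soon as a single mode with a nonzero sliding component is allowed. In particular, the non-interpenetration condition $[u]\cdot\nu\ge0$ is not sufficient. Our counterexamples have jump sets of uncontrolled area, and they say nothing about the case $\Hn(J_u)<\infty$.

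Theorem~\ref{t:trunc} may be useful beyond elasticity. Remark~\ref{r:pointwise} is a one-sided version of the pointwise inequality which underlies the estimates of Crippa and De Lellis \cite{CDL} for flows of Sobolev vector fields. We have not determined the optimal integrability of the rotation up to the boundary, nor whether the constant in \eqref{e:bad} can be chosen independent of the dimension.

\end{document}
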